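\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[marginratio=1:1]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\bb}{\mathbb}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator*{\colim}{colim}

\title{Periodic homotopy and the conjugacy problem for involutions of the Hilbert cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the Tate-valued Frobenius, we develop a method for passing from height $h$ to height $h+1$ in the unstable periodic homotopy of finite $\bb{Z}/p$-complexes. We apply it to actions of a finite group on the Hilbert cube which are free away from one fixed point. Anderson conjectured that there is just one such involution up to conjugacy. We show that, for every non-trivial finite group, there are continuum many conjugacy classes, and that they cannot be classified by real numbers: equality of countable sets of reals is Borel reducible to conjugacy.
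\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background.} An action of a non-trivial finite group $G$ is \emph{based-free} if it fixes one point and is free on the complement of that point. The product $Q_G$ of countably many copies of the cone on $G$ is homeomorphic to the Hilbert cube $Q$, and the diagonal action on it is called the \emph{standard} based-free action. For $G=\bb{Z}/2$ this is the involution $y\mapsto -y$ of $[-1,1]^{\bb{N}}$. In 1966 Anderson conjectured that every based-free involution of $Q$ is conjugate to the standard one; see \cite[Problem 930]{West90} and \cite{vMW20}.

Wong \cite{Wong74} proved that an involution is standard if its fixed point has a basis of contractible invariant neighbourhoods. West and Wong \cite{WestWong79} showed that a based-free action of a finite group is standard exactly when its orbit space is an absolute retract, and Berstein and West \cite{BersteinWest78} treated compact Lie groups. This criterion has been verified in natural examples, such as the polarity of convex sets \cite{HJ22}. The classification of based-free actions has nevertheless remained open, and the recent paper \cite{vMW26} records Anderson's conjecture as unresolved.

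For arbitrary homeomorphisms of $Q$, Bruin and Vejnar \cite{BruinVejnar} proved that conjugacy is as complicated as an orbit equivalence relation can be. Their construction stores information in the fixed point set. For a based-free action that set is a point, and its complement is contractible. The invariants we construct are instead read off from the system of punctured neighbourhoods of the fixed point.

\subsection{Ghosts and heights.} Collapsing an invariant $Z$-set of trivial shape in $Q_G$ produces a new action on a Hilbert cube. We therefore look for towers of finite complexes whose bonding maps are null-homotopic once the action is forgotten, but whose composites are equivariantly essential. Towers with a related property were built by Kahn \cite{Kahn65} from Adams' periodic self-map, and used by Taylor \cite{Taylor75}; there, $K$-theory detects all the composites. Here we will change the detecting theory at every step.

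Fix a prime $p$ and a cyclic group $C$ of order $p$. Let $\lambda$ be the reduced complex regular representation, and let $S_N$ be the unit sphere of $N\lambda$. The action on $S_N$ is free, and $\bigcup_N S_N=EC$. By a \emph{$C$-complex} we mean a finite pointed $C$-CW complex; it is based-free if the base point is its only fixed point. For $N\ge 1$, a $C$-map $g:X'\to X$ is an \emph{$N$-ghost} if
\[X'\wedge S_{N+}\longrightarrow X'\xrightarrow{\ g\ }X\]
is equivariantly null-homotopic. Any ghost is non-equivariantly null-homotopic.

In Definition \ref{def:visible} we will say that a $C$-map $f:X\to Y$ is \emph{$h$-visible} if, roughly, it carries an equivariant $v_h$-periodic homotopy class of $X$ to a class detected by the algebra of Morava $E$-cochains of $Y$. A visible map is equivariantly essential. Our main technical result is the following.

\begin{theorem}\label{thm:raise}
Let $f:X\to Y$ be an $h$-visible map of $C$-complexes, where $h\ge1$ and $Y$ is based-free. For every $N_1\ge1$ there are a $C$-complex $B$ and an $N_1$-ghost $g:B\to X$, sending $B^C$ to the base point, such that $fg$ is $(h+1)$-visible.
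\end{theorem}

The ghost is easy to describe. A periodic class extends over any given $S_N$ after multiplication by a power of $v_h$, and such an extension determines a map out of a representation sphere. This resembles the root invariant, which is expected to raise height \cite{MahowaldRavenel93}, in keeping with the height shift in Tate cohomology \cite{GreenleesSadofsky96}. To detect the new map we use the Frobenius of Nikolaus and Scholze \cite{NikolausScholze18}. On the cochains of a finite complex, Frobenius is restriction to the fixed point set, whereas on a square-zero algebra it vanishes. Comparing these two facts gives a secondary localization map from height $h+1$ to height $h$. The use of Frobenius to control homotopy fixed points goes back to the work of Miller and Lannes on Sullivan's conjecture \cite{Miller84,Lannes92}; its triviality on the cochains of finite complexes is also central to \cite{Yuan23}.

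\subsection{Conjugacy classes.} Iterating Theorem \ref{thm:raise} gives one tower. Because $N_1$ is arbitrary, we can make the tower branch at every stage, in such a way that the branch can be recovered from the result. This leads to our main theorem. As usual, we code compact metrizable $G$-spaces by closed invariant subsets of $[0,1]^{G\times\bb{N}}$.

\begin{theorem}\label{thm:main}
Let $G$ be a non-trivial finite group. There are a Cantor set $\mathcal{P}$ and a Borel assignment $a\mapsto\alpha_a$, from sequences $a=(a_1,a_2,\dots)$ in $\mathcal{P}$ to non-standard based-free actions of $G$ on a Hilbert cube, such that
\[\alpha_a\text{ is conjugate to }\alpha_{a'}\quad\Longleftrightarrow\quad\{a_i:i\in\bb{N}\}=\{a'_i:i\in\bb{N}\}.\]
\end{theorem}

Equality of countable sets of reals is not Borel reducible to any countable Borel equivalence relation, and in particular not to equality of reals; see \cite{Gao09}. Thus we obtain

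\begin{corollary}\label{cor:main}
Every non-trivial finite group has continuum many conjugacy classes of based-free actions on $Q$, and these admit no Borel complete invariant with values in a Polish space. In particular Anderson's conjecture is false. For $G=\bb{Z}/2$ there are continuum many pairwise non-homeomorphic orbit spaces, none of which is an absolute retract.
\end{corollary}

Theorem \ref{thm:main} is a lower bound for the complexity of conjugacy. We do not determine the exact complexity.

\subsection{Outline of the paper.} Section 2 constructs the secondary localization map, and Section 3 introduces visible maps. Section 4 produces the periodic classes on representation spheres to which the localization map is applied. Theorem \ref{thm:raise} is proved in Section 5. Sections 6 and 7 then build the tree of ghosts and the actions on the Hilbert cube.

\section{Algebraic preliminaries}

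We work in $\infty$-categories. A spectrum or algebra with $C$-action is a functor on $BC$, and objects for which no action is specified have the trivial one. We write $\bb{S}$ for the sphere spectrum, $\Hom$ for function spectra and $D$ for the dual, and often omit $\Sigma^\infty$. For a spectrum $P$ with $C$-action we put
\[P^{(N)}=\Hom(S_{N+},P)^{hC}.\]

\subsection{Derivations.} Let $\Alg$ be the category of non-unital $E_\infty$-ring spectra, and let $\triv:\Sp\to\Alg$ give a spectrum the zero multiplication. This functor has a left adjoint, and exhibits $\Sp$ as the stabilization of $\Alg$ \cite{BasterraMandell05}, \cite[\S7.3.4]{HA}. The universal property of stabilization \cite[Corollary 1.4.2.23]{HA} then says:

\begin{lemma}\label{lem:triv}
If $\mathcal{D}$ is stable, composition with $\triv$ is an equivalence from exact functors $\mathcal{D}\to\Sp$ to functors $\mathcal{D}\to\Alg$ preserving finite limits. Its inverse takes underlying spectra.
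\end{lemma}

In particular there are equivalences of algebras
\begin{equation}\label{eq:triv}
\triv(M)^{tC}\simeq\triv(M^{tC}),\qquad \triv(M)\otimes J\simeq\triv(M\otimes J),
\end{equation}
natural in the spectrum $M$ and the algebra $J$. So after tensoring with a trivial algebra, a map of algebras depends only on its underlying map of spectra.

For a finite pointed complex $Z$, let $I(Z)=DZ$ be its algebra of reduced cochains. If $A$ is another finite pointed complex, then $J^A\simeq I(A)\otimes J$ for any algebra $J$, and $I(A\wedge Z)\simeq I(Z)^A$. Let $\bb{L}_Z$ be the value on $I(Z)$ of the left adjoint of $\triv$, and set
\[\Der(Z;M)=\Hom(\bb{L}_Z,M),\qquad\text{so that}\qquad\Omega^\infty\Der(Z;M)=\Map_{\Alg}(I(Z),\triv M).\]
This is covariant in $Z$. Forgetting multiplications gives a map $\Der(Z;M)\to Z\otimes M$.

Any functor $\mathcal{F}$ from pointed complexes to spectra with $\mathcal{F}(*)=0$ has assembly maps $A\otimes\mathcal{F}(Z)\to\mathcal{F}(A\wedge Z)$, and natural transformations commute with them. For $\Der(-;M)$, assembly is adjoint to the map which sends $\xi:I(Z)\to\triv(M)$ to
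\[\xi^A:I(A\wedge Z)\to\triv(DA\otimes M).\]

\subsection{The Frobenius.}

\begin{lemma}\label{lem:frob}
For algebras $J$ with $C$-action there is a natural $C$-map of algebras $\varphi:J\to J^{tC}$, where the target has the trivial action, with the following properties.
\begin{enumerate}
\item If $J=I(Z)$ for a finite complex $Z$ with trivial action, then $\varphi$ is naturally homotopic to the canonical map $J\to J^{hC}\to J^{tC}$.
\item If $J=\triv(M)$, then $\varphi$ is naturally null.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point $b\in BC$ determines a $p$-th tensor power functor $N_b:\Sp\to\Sp^{BC}$. On unital $E_\infty$-rings it is left adjoint to evaluation at $b$. The functor $(N_b-)^{tC}$ is exact and lax symmetric monoidal, and the identity is initial among such functors \cite[Proposition III.3.1]{NikolausScholze18}. Hence the Tate diagonals $P\to(N_bP)^{tC}$ form a family indexed by $b\in BC$. For a unital $E_\infty$-ring $R$ with $C$-action, the composites
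\[R_b\to(N_bR_b)^{tC}\to R^{tC}\]
are natural in $b$ and $R$, so they define a $C$-map to the constant family $R^{tC}$. Apply this to the augmentation $\bb{S}\oplus J\to\bb{S}$ and take fibres to obtain $\varphi$.

On unpointed finite complexes, the functor $Z\mapsto(\bb{S}^Z)^{tC}\simeq(\bb{S}^{tC})^Z$ is right Kan extended from the point. The space of natural ring maps into it from $\bb{S}^Z$ is thus the space of ring maps $\bb{S}\to\bb{S}^{tC}$, which is contractible. So is the space of $BC$-families of them. This gives (1).

By Lemma \ref{lem:triv}, the restriction of $\varphi$ to trivial algebras is a $BC$-family of natural transformations of exact functors $M_b\to M^{tC}$. Evaluation at $b$ is corepresented by $\bb{S}[C]$, so the spectrum of such transformations is $\bb{S}[C]^{tC}=0$. This gives (2).
\end{proof}

\subsection{A secondary localization map.} If $B$ is a $C$-complex, then $B/B^C$ has finitely many cells, all free, so restriction $I(B)^{tC}\to I(B^C)^{tC}$ is an equivalence. A $C$-map $\xi:I(B)\to\triv(M)$ therefore determines a map of algebras
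\begin{equation}\label{eq:theta}
\theta(\xi):I(B^C)\longrightarrow I(B^C)^{tC}\simeq I(B)^{tC}\xrightarrow{\ \xi^{tC}\ }\triv(M^{tC}).
\end{equation}
If $\mathrm{res}:I(B)\to I(B^C)$ is the restriction, Lemma \ref{lem:frob} supplies equivariant homotopies
\begin{equation}\label{eq:null}
\theta(\xi)\circ\mathrm{res}\ \simeq\ \xi^{tC}\circ\varphi\ \simeq\ \varphi\circ\xi\ \simeq\ 0,
\end{equation}
natural in the pair $(B,\xi)$.

We will use this as follows. Let $A$ be a finite pointed complex with trivial action and let $\beta:\Sigma A\wedge S_{N'+}\to Y$ be a $C$-map. Polar coordinates identify $S^{N'\lambda}/S^0$ with $S^1\wedge S_{N'+}$. For $N<N'$, define
\[\beta^\sharp:A\wedge S^{N\lambda}\subset A\wedge S^{N'\lambda}\longrightarrow\Sigma A\wedge S_{N'+}\xrightarrow{\ \beta\ }Y.\]
This sends the fixed set $A$ to the base point. The first inclusion is an $(N'-N)$-ghost: a null-homotopy is $(z,y,t)\mapsto z\wedge ty$, where $t\in[0,\infty]$ and $y$ lies in the unit sphere of the complementary summand $(N'-N)\lambda$. So $\beta^\sharp$ is an $(N'-N)$-ghost too.

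\begin{proposition}\label{prop:secondary}
Suppose that $Y$ is based-free and $1\le N_0\le\min(N,N'-N)$. Let $\xi\in\pi_0\Der(A\wedge S^{N\lambda};M)^{hC}$. If $\beta^\sharp_*\xi=0$ in $\pi_0\Der(Y;M)^{hC}$, then the $C$-map of algebras
\begin{equation}\label{eq:secondary}
I(Y)\xrightarrow{\ \beta^*\ }I(A)^{S^1\wedge S_{N_0+}}\xrightarrow{\ \theta(\xi)\ }\triv(M^{tC})^{S^1\wedge S_{N_0+}}
\end{equation}
is null.
\end{proposition}

\begin{proof}
Write $\ell(Z)=\Omega^\infty\Der(Z;M^{tC})$. For a $C$-complex $B$, let $\mathcal{J}(B)$ be the homotopy fibre of
\[\ell(B^C)\longrightarrow\Map_C(S_{N_0},\ell(B)).\]
The map \eqref{eq:theta} and the null-homotopy \eqref{eq:null} together define
\[\rho:\Omega^\infty\Der(B;M)^{hC}\longrightarrow\mathcal{J}(B).\]
This is natural in $B$. Comparing with $B=*$ shows that it preserves base points.

Now take $B=A\wedge S^{N\lambda}$ and $B'=A\wedge S^{N'\lambda}$. Since $N_0\le N$, the formula $(z,y,t)\mapsto z\wedge ty$ gives an equivariant family of null-homotopies of $A\to B$, parametrized by $y\in S_{N_0}$. It determines a second point $\rho_0\in\mathcal{J}(B)$ lying over $\theta(\xi)$. The components of $\rho(\xi)$ and $\rho_0$ differ by the action of an element of $\pi_1\Map_C(S_{N_0},\ell(B))$. As $B\to B'$ is an $N_0$-ghost, this element dies in $\pi_1\Map_C(S_{N_0},\ell(B'))$. So $\rho(\xi)$ and $\rho_0$ have the same image in $\pi_0\mathcal{J}(B')$, and hence in $\pi_0\mathcal{J}(Y)$.

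The image of $\rho(\xi)$ is $\rho(\beta^\sharp_*\xi)$, which is trivial by hypothesis. Since $Y^C=*$, we have $\mathcal{J}(Y)=\Omega\Map_C(S_{N_0},\ell(Y))$, and the image of $\rho_0$ is the loop
\[(t,y)\longmapsto\beta(t,-,y)_*\,\theta(\xi).\]
This loop is the map \eqref{eq:secondary}.
\end{proof}

\section{Periodic homotopy and visible maps}

\subsection{The Bousfield--Kuhn functor.} For $h\ge1$, let $E_h$ be Morava $E$-theory with residue field $\bb{F}_{p^h}$, let $L_h$ be $E_h$-localization, and write $I_h=(p,v_1,\dots,v_{h-1})$. We use the periodicity theorem \cite{HopkinsSmith98} freely. We also need the following facts, the first three of which concern the Bousfield--Kuhn functor $\Phi_h$ from pointed spaces to $T(h)$-local spectra.

\begin{enumerate}
\item[(P1)] The functor $\Phi_h$ preserves finite limits, and $\Phi_h\Omega^\infty\simeq L_{T(h)}$. In particular there is a stabilization map $s:\Phi_hZ\to L_{T(h)}\Sigma^\infty Z$. If $A$ is a finite complex of type $h$ with a $v_h$-self-map $\Sigma^eA\to A$, then naturally in $Z$
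\[\pi_j\Hom(A,\Phi_hZ)\cong\colim_m\,[\Sigma^{me+j}A,Z].\]
The identity of $A$ represents a map $\iota_A:\Sigma^\infty A\to\Phi_hA$, and $s\iota_A$ is the localization map. A map $\beta:A\wedge S^j\to Z$ represents the composite of $\Sigma^j\iota_A$, assembly and $\Phi_h\beta$. See \cite[Theorem 1.1 and \S3]{Kuhn08}.

\item[(P2)] For a suitable $d$, the functor $\Phi_h$ has a left adjoint $\Theta$ when restricted to $d$-connected $L_h^f$-local spaces. For any $Z$, the maps $Z\leftarrow Z\langle d\rangle\to L_h^f(Z\langle d\rangle)$ are $\Phi_h$-equivalences, and the second is a $T(h)$-homology equivalence. See \cite[Theorem 5.4]{Bousfield01}, \cite{Heuts21} and \cite[\S2]{EHMM}.

\item[(P3)] If $S$ is an odd-dimensional sphere, the map from $S$ to the stage $P_{p^h}S$ of its Goodwillie tower is a $\Phi_h$-equivalence \cite[Theorem 4.1]{AroneMahowald99}. The $n$-th layer of the tower is $\Omega^\infty(\partial_n\otimes S^{\wedge n})_{h\Sigma_n}$, where $\partial_n$ is a finite spectrum with $\Sigma_n$-action and $\partial_1=\bb{S}$.

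\item[(P4)] For a finite group, the norm identifies homotopy orbits with homotopy fixed points in $T(h)$-local spectra and in $K(h)$-local spectra \cite{Kuhn04}.
\end{enumerate}

The next map is the comparison map of Behrens and Rezk \cite{BehrensRezk20}. We include a construction which makes evident the one property we need.

\begin{lemma}\label{lem:compare}
For finite pointed $Z$ there is a natural map $\kappa:\Phi_hZ\to\Der(Z;\bb{S}_{K(h)})$ whose composite with the forgetful map to $L_{K(h)}\Sigma^\infty Z$ is induced by $s$.
\end{lemma}

\begin{proof}
Taking left adjoints in $\Phi_h\Omega^\infty\simeq\id$, on $T(h)$-local spectra, gives $L_{T(h)}\Sigma^\infty\Theta\simeq\id$. Under this equivalence the counit of $\Theta\dashv\Phi_h$ stabilizes to $s$. The functor $P\mapsto\Hom(\Theta P,\bb{S}_{K(h)})$ takes colimits of $T(h)$-local spectra to limits of algebras. By Lemma \ref{lem:triv} it is therefore $\triv\,\Hom(P,\bb{S}_{K(h)})$. The counit and (P2) now give a natural map of algebras
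\[I(Z)\to\Hom\bigl(L_h^f(Z\langle d\rangle),\bb{S}_{K(h)}\bigr)\to\triv\,\Hom(\Phi_hZ,\bb{S}_{K(h)}),\]
whose underlying map is dual to $s$. This is adjoint to the required $\kappa$.
\end{proof}

For $K(h)$-local $M$, we also write $\kappa$ for the induced map $L_{K(h)}(M\otimes\Phi_hZ)\to\Der(Z;M)$.

\subsection{Visible maps.} Being natural, $\kappa$ is equivariant when $Z$ is a $C$-complex.

\begin{definition}\label{def:visible}
A map $f:X\to Y$ of $C$-complexes is \emph{$h$-visible} if the composite
\[\psi(f):(\Phi_hX)^{hC}\xrightarrow{\ \kappa\ }\Der(X;E_h)^{hC}\xrightarrow{\ f_*\ }\Der(Y;E_h)^{hC}\]
is not null.
\end{definition}

A visible map is not equivariantly null-homotopic. If $fg$ is $h$-visible then so is $f$.

\begin{lemma}\label{lem:linear}
Let $V$ be a finite spectrum. If
\[f_*\kappa:\pi_*\bigl(L_{K(h)}(E_h\otimes V\otimes\Phi_hX)\bigr)^{hC}\to\pi_*\Der(Y;E_h\otimes V)^{hC}\]
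is non-zero, then $f$ is $h$-visible.
\end{lemma}

\begin{proof}
By (P4), the source is the homotopy of $V\otimes L_{K(h)}(E_h\otimes(\Phi_hX)^{hC})$. The map is obtained from $\psi(f)$ by extending $E_h$-linearly and tensoring with $V$.
\end{proof}

Let $x\in E_{h+1}^*(BC)$ be the Euler class of $\lambda$, and set
\[R_h=E_{h+1}^{tC}=E_{h+1}^{BC}[x^{-1}].\]
Since $E_{h+1}^*(BC)$ is finite free over $E_{h+1}^*$, the ring spectrum $R_h$ is even and Landweber exact. The form of the $p$-series shows that $\pi_*R_h/I_h$ is non-zero and that $v_h$ is a unit in it. In particular $R_h$ is $E_h$-local.

If $F$ is a finite spectrum of type $h$, then $L_{K(h)}DF=L_hDF$. So a map $b:F\to(\Phi_hX)^{hC}$ gives a class
\[\delta_b=f_*\kappa(b)\in\pi_0\Der(Y;L_hDF)^{hC}.\]
We call $(b,N_0)$ a \emph{witness} for $f$ if $\delta_b$ has non-zero image in $\pi_0\Der(Y;DF\otimes E_h)^{(N_0)}$.

\begin{lemma}\label{lem:witness}
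A map is $h$-visible if and only if it has a witness. If $(b,N_0)$ is a witness, then $\delta_b$ also has non-zero image in $\pi_0\Der(Y;DF\otimes R_h)^{(N_0)}$.
\end{lemma}

\begin{proof}
The $E_h$-cohomology groups of a finite spectrum are profinite, and cofiltered limits of profinite groups are exact. Hence a non-null map to $E_h$, from a filtered colimit of finite spectra, is non-null on one of them.

The map $\psi(f)$ is a pairing $(\Phi_hX)^{hC}\otimes(\bb{L}_Y)_{hC}\to E_h$. Up to $K(h)$-equivalence, the first factor is a filtered colimit of finite spectra of type at least $h$. The second is the colimit of the spectra $(\bb{L}_Y\otimes S_{N+})_{hC}$. So a visible map has a witness, and the converse is clear.

Given a witness, there is likewise a finite spectrum $P$ mapping to $(\bb{L}_Y\otimes S_{N_0+})_{hC}$ on which $\delta_b$ restricts to a class $z\in\pi_0L_h(DF\otimes DP)$ with non-zero image in $E_h$-homology. By Landweber exactness, $\pi_*(E_h\otimes R_h)$ is flat over $\pi_*E_h$. It is non-zero modulo the maximal ideal, because $\pi_*R_h/I_h$ is non-zero of height $h$. It is therefore faithfully flat. So $z$ is non-zero in $(E_h\otimes R_h)$-homology, and hence in $R_h$-homology.
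\end{proof}

\section{Tate classes on representation spheres}

In this section we fix $h\ge1$ and a finite spectrum $V$ of type $h$, and abbreviate
\[E=E_{h+1},\qquad\Phi=\Phi_{h+1},\qquad M=E\otimes V.\]
For a spectrum $Z$ with $C$-action, put
\[\tau(Z)=\pi_*\bigl(L_{K(h+1)}(M\otimes Z)\bigr)^{hC}\,[x^{-1}].\]
This takes cofibre sequences to long exact sequences. For finite $Z$ it is $\pi_*(M\otimes Z)^{tC}$. Let $U=\bb{C}\oplus\lambda$ be the complex regular representation, and let
\[W_r=\bb{R}\oplus rU=\bb{R}^{2r+1}\oplus r\lambda.\]

\begin{proposition}\label{prop:lift}
For all sufficiently large $r$, stabilization $s:\tau(\Phi S^{W_r})\to\tau(S^{W_r})$ is surjective.
\end{proposition}

The obstructions to surjectivity will be killed by Euler classes. For $n\ge2$, let $\Gamma=\Sigma_n\times C$, let $\bar\rho_n$ be the reduced real permutation representation of $\Sigma_n$, and let $e_n\in E^*(B\Gamma)$ be the Euler class of the complex representation $U\otimes_{\bb{R}}\bar\rho_n$.

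\begin{lemma}\label{lem:nilpotent}
There is a $j$ such that $(xe_n)^j$ annihilates $\pi_*(M\otimes Z)^{h\Gamma}$ for every spectrum $Z$ with $\Gamma$-action.
\end{lemma}

\begin{proof}
Let $H\subset\Gamma$ be abelian. We first show that $xe_n$ is nilpotent in $E^*(BH)/I_h$, by showing that it lies in every prime $\mathfrak{p}$ containing $I_h$. Let $k$ be an algebraic closure of the residue field of $\mathfrak{p}$, and $\bb{G}$ the $p$-divisible group of $E$. By \cite[\S5]{HKR00}, the prime determines a homomorphism from the character group of $H$ to $\bb{G}(k)$, and the Euler class of a character lies in $\mathfrak{p}$ exactly when the character maps to zero.

Over $k$, the group $\bb{G}$ has height $h+1$ and its connected part has height at least $h$. So $\bb{G}(k)$ is zero or $\bb{Q}_p/\bb{Z}_p$. The homomorphism is thus evaluation at an element $(\sigma,c)\in H$ of $p$-power order. It follows that the Euler class of a representation lies in $\mathfrak{p}$ exactly when $(\sigma,c)$ fixes a non-zero vector.

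If $c=1$ then $x\in\mathfrak{p}$. If $c\ne1$, then every $p$-th root of unity is an eigenvalue of $c$ on $U$. Some $p$-th root of unity is also an eigenvalue of $\sigma$ on $\bar\rho_n\otimes\bb{C}$. Indeed, $1$ is an eigenvalue if $\sigma$ has at least two cycles; otherwise $p$ divides $n$, and the primitive $p$-th roots are eigenvalues. So $(\sigma,c)$ fixes a non-zero vector of $U\otimes\bar\rho_n$, and $e_n\in\mathfrak{p}$.

Since $V$ has type $h$, each generator of $I_h$ acts nilpotently on the $E$-module $M$. Therefore a power of $xe_n$, independent of $Z$, annihilates $\pi_*(M\otimes Z)^{hH}$.

Finally, let $\mathrm{Fl}$ be the complete flag manifold of a faithful unitary representation of $\Gamma$. It is a finite $\Gamma$-CW complex with abelian stabilizers. By induction over its cells, a power of $xe_n$ independent of $Z$ annihilates $\pi_*\Hom(\mathrm{Fl}_+,M\otimes Z)^{h\Gamma}$. By the projective bundle theorem, $\pi_*(M\otimes Z)^{h\Gamma}$ injects into this module.
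\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
Let $P_r$ be the fibre of $s$ on $S^{W_r}$. This sphere has odd dimension, so by (P1) and (P3) the spectrum $P_r$ has a finite equivariant filtration with layers
\[L_{T(h+1)}\bigl(\partial_n\otimes S^{W_r\otimes\bb{R}^n}\bigr)_{h\Sigma_n},\qquad 2\le n\le p^{h+1}.\]
By (P4), the value of $\tau$ on such a layer is $\pi_*(M\otimes\partial_n\otimes S^{W_r\otimes\bb{R}^n})^{h\Gamma}[x^{-1}]$.

Assembly gives filtered maps $S^{jU}\otimes P_r\to P_{r+j}$. On the $n$-th layer these are induced by the diagonal inclusion $jU\subset jU\otimes\bb{R}^n$, whose complement is $jU\otimes\bar\rho_n$. Up to a Thom isomorphism, their effect on $\tau$ is multiplication by $e_n^j$. By Lemma \ref{lem:nilpotent}, there is a $j$ for which this vanishes on every layer and for every $r$. Composing one such map for each layer, we find that
\[\tau(S^{(r-1)U}\otimes P_1)\to\tau(P_r)\]
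is zero for all large $r$.

Assembly also gives a map of fibre sequences which is an equivalence $S^{(r-1)U}\otimes S^{W_1}\simeq S^{W_r}$ on the stable terms. So the boundary map $\tau(S^{W_r})\to\tau(\Sigma P_r)$ factors through the suspension of the zero map above, and $s$ is surjective.
\end{proof}

\section{Raising the height}

\begin{proof}[Proof of Theorem \ref{thm:raise}]
Choose a witness $(b,N_0)$ for $f$, where $b:F\to(\Phi_hX)^{hC}$. Let $V=F\otimes DF$, with unit $\eta:\bb{S}\to V$, and let $M=E_{h+1}\otimes V$. Thus $M^{tC}=R_h\otimes V$. Choose $r\ge N_0$ as in Proposition \ref{prop:lift}, and put
\[d=2r+1,\qquad W=W_r=\bb{R}^d\oplus r\lambda,\qquad N'=r+\max(N_0,N_1).\]

\emph{Step I: the ghost.} Since $\Phi_h$ preserves finite limits, $(\Phi_hX)^{(N')}\simeq\Phi_h\Map_C(S_{N'},X)$. Precomposing $b$ with a power of a $v_h$-self-map replaces $F$ by a suspension. It does not change $V$, and it leaves $(b,N_0)$ a witness. So by (P1) we may assume that
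\[F=\Sigma^\infty(\Sigma A\wedge S^d)\]
for a finite complex $A$ such that $\Sigma A$ has a $v_h$-self-map, and that the restriction of $b$ to $S_{N'}$ is represented by a $C$-map
\[\beta:\Sigma A\wedge S^d\wedge S_{N'+}\to X.\]
Let $B=A\wedge S^W$ and $g=\beta^\sharp:B\to X$. This is an $N_1$-ghost, and it sends $B^C$ to the base point.

Let $t=\kappa(\iota_{\Sigma A}):I(\Sigma A)\to\triv(L_hD\Sigma A)$. Since $\kappa$ is natural and commutes with assembly, the restriction of $\delta_b$ to $S_{N_0}$ is the composite
\begin{equation}\label{eq:delta}
I(Y)\xrightarrow{(f\beta)^*}\bigl(I(\Sigma A)\otimes I(S^d)\bigr)^{S_{N_0+}}\xrightarrow{\ t\otimes1\ }\bigl(\triv(L_hD\Sigma A)\otimes I(S^d)\bigr)^{S_{N_0+}}.
\end{equation}
Here the last algebra is $\triv(L_hDF)^{S_{N_0+}}$, by \eqref{eq:triv}.

\emph{Step II: a class of height $h+1$.} The inclusion $S^d\to S^W$ identifies $\tau(S^W)$ with $\pi_*\Sigma^d(R_h\otimes V)$. Apply Proposition \ref{prop:lift} to the class of $\eta$, clear the power of $x$, and use the periodicity of $E_{h+1}$ to adjust the degree. We obtain a class in
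\[\pi_d\bigl(L_{K(h+1)}(M\otimes\Phi_{h+1}S^W)\bigr)^{hC}\]
whose image in $\tau(S^W)$ is $u\eta$, for some unit $u\in\pi_0R_h$. Its image under $\kappa$ is a $C$-map $\xi_0:I(S^W)\to\triv(\Sigma^{-d}M)$. By Lemma \ref{lem:compare} and \eqref{eq:theta}, the map of spectra underlying
\[\theta_0=\theta(\xi_0):I(S^d)\to\triv(\Sigma^{-d}R_h\otimes V)\]
is $\Sigma^{-d}(u\eta)$.

Now set $\xi=\xi_0^A:I(B)\to\triv(DA\otimes\Sigma^{-d}M)$. Since $\kappa$ commutes with assembly, $\xi$ lies in the image of
\[\pi_0\bigl(L_{K(h+1)}(DA\otimes\Sigma^{-d}M\otimes\Phi_{h+1}B)\bigr)^{hC}.\]
Since $A$ is finite, $\theta(\xi)=\theta_0^A$. By Lemma \ref{lem:linear} at height $h+1$, it suffices to show that $(fg)_*\xi\ne0$.

\emph{Step III: detection.} Suppose that $(fg)_*\xi=0$. Apply Proposition \ref{prop:secondary} to $f\beta$, with $A\wedge S^d$ in place of $A$ and with $N=r$. It shows that
\[I(Y)\xrightarrow{(f\beta)^*}\bigl(I(\Sigma A)\otimes I(S^d)\bigr)^{S_{N_0+}}\xrightarrow{1\otimes\theta_0}\bigl(I(\Sigma A)\otimes\triv(\Sigma^{-d}R_h\otimes V)\bigr)^{S_{N_0+}}\]
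is null. Compose with $t\otimes1$, and interchange $t\otimes1$ and $1\otimes\theta_0$. We find that \eqref{eq:delta} becomes null after applying $1\otimes\theta_0$ to its target.

The first tensor factor is now a trivial algebra, so by \eqref{eq:triv} the map $1\otimes\theta_0$ is just the change of coefficients
\[1\otimes u\eta:L_hDF\longrightarrow DF\otimes R_h\otimes V.\]
But $u$ is a unit, and $1\otimes\eta:DF\to DF\otimes V$ is a split monomorphism. Hence $\delta_b$ vanishes in $\pi_0\Der(Y;DF\otimes R_h)^{(N_0)}$, contradicting Lemma \ref{lem:witness}.
\end{proof}

The complex $B$ is not based-free, but this is remedied by a second application.

\begin{corollary}\label{cor:free}
Let $f_1,\dots,f_m$ be $h$-visible maps from $X$ to based-free $C$-complexes. For every $N_1\ge1$ there are a based-free $C$-complex $X'$ and an $N_1$-ghost $g:X'\to X$ such that every $f_ig$ is $(h+2)$-visible.
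\end{corollary}

\begin{proof}
By taking wedges we may assume $m=1$. Applying Theorem \ref{thm:raise} twice gives ghosts $B_2\to B_1\to X$ whose composite with $f_1$ is $(h+2)$-visible. The map $B_2\to B_1$ factors through $X'=B_2/B_2^C$. The resulting map $X'\to X$ factors through the $N_1$-ghost $B_1\to X$, and so has the required properties.
\end{proof}

\section{A tree of ghosts}

Let $A$ be a simply connected mod $p$ Moore space admitting a $v_1$-self-map. From now on we fix the based-free complex
\[Y=C_+\wedge A.\]

\begin{lemma}\label{lem:start}
The identity of $Y$ is $1$-visible.
\end{lemma}

\begin{proof}
Consider the composite
\[\Sigma^\infty A\xrightarrow{\iota_A}\Phi_1A\simeq(C_+\otimes\Phi_1A)^{hC}\to(\Phi_1Y)^{hC}\xrightarrow{\psi(\id)}\Der(Y;E_1)^{hC}.\]
Forget the action, apply the forgetful map to $Y\otimes E_1$, and project to one wedge summand. By Lemma \ref{lem:compare} and (P1), the result is the unit map $\Sigma^\infty A\to A\otimes E_1$. This is non-zero because $A$ has type $1$.
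\end{proof}

For finite or infinite binary words, we write $u\preceq w$ if $u$ is an initial segment of $w$.

\begin{proposition}\label{prop:tree}
There are based-free $C$-complexes $X_u$, indexed by finite binary words, with $X_\emptyset=Y$, and ghosts $X_{u0}\to X_u$ and $X_{u1}\to X_u$, with the following property. Let $f_w:X_w\to Y$ be the composite, and let $q_u:Y\to Y_u$ be the inclusion into the reduced mapping cone of $f_{u1}$. Then $f_w$ is $(2|w|+1)$-visible, and so is $q_uf_w$ whenever $u0\preceq w$.
\end{proposition}

\begin{proof}
We take all maps to be cellular, so each $Y_u$ is a based-free $C$-complex. The induction starts with Lemma \ref{lem:start}. Suppose that $X_w$ has been constructed, and let $\mathcal{T}$ be the finite set consisting of $f_w$ and the maps $q_uf_w$ with $u0\preceq w$.

Apply Corollary \ref{cor:free} to $\mathcal{T}$, with $N_1=1$, to obtain $X_{w0}\to X_w$. Choose a witness $(b,N_0)$ for $f_{w0}$. Then apply Corollary \ref{cor:free} to $\mathcal{T}$ again, this time with $N_1=N_0$, to obtain $X_{w1}\to X_w$.

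It remains only to check that $q_wf_{w0}$ is visible. Since $f_{w1}$ is an $N_0$-ghost, the projection $Y\wedge S_{N_0+}\to Y$ extends to a $C$-map $Y_w\wedge S_{N_0+}\to Y$. This is an equivariant family of left inverses to $q_w$, parametrized by $S_{N_0}$. Consequently
\[\Der(Y;M)^{(N_0)}\to\Der(Y_w;M)^{(N_0)}\]
is split injective for every $M$, and $(b,N_0)$ is also a witness for $q_wf_{w0}$.
\end{proof}

\section{Actions on the Hilbert cube}

Let $G$ be a non-trivial finite group, and take $C\subset G$ to be any subgroup of prime order.

\subsection{The construction.} Put $\widehat{X}_u=G_+\wedge_CX_u$. These are based-free $G$-complexes, and the maps between them induced by the ghosts are non-equivariantly null-homotopic.

Each $\widehat{X}_u$ embeds equivariantly in $Q_G$. Indeed, a bump function supported in an open set with disjoint translates defines a $G$-map to the cone on $G$, and countably many such maps separate points. A countable product of copies of $Q_G$ is again $Q_G$, so we may fix an equivariant embedding $\prod_u\widehat{X}_u\subset Q_G$. For $\omega\in2^{\bb{N}}$, with initial segments $\omega|k$, we then have
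\[K_\omega=\varprojlim_k\widehat{X}_{\omega|k}\subset\prod_u\widehat{X}_u\subset Q_G,\]
where the coordinates off the branch $\omega$ are set equal to the base point.

Let $\mathbf{Q}=Q_G^{\bb{N}\times\bb{N}}\times Q_G$. Given a sequence $a=(a_1,a_2,\dots)$ in $2^{\bb{N}}$, place a copy of $K_{a_i}$ in the $(i,j)$-th factor for every $i$ and $j$, with all other coordinates at the base point. Call the union $K_a\subset\mathbf{Q}$. It is the inverse limit of the based-free $G$-complexes
\[Z_k=\bigvee_{i,j\le k}\widehat{X}_{a_i|k},\]
where $Z_{k+1}\to Z_k$ collapses the new summands and is given by the ghosts on the others.

These bonding maps are null-homotopic, so $K_a$ has trivial shape. It is a $Z$-set, because its last coordinate is constant. Chapman's complement theorem \cite{Chapman72} says that two $Z$-sets in the Hilbert cube have homeomorphic complements if and only if they have the same shape. So $\mathbf{Q}\setminus K_a$ is homeomorphic to the complement of a point in $Q$. Passing to one-point compactifications shows that $\mathbf{Q}/K_a$ is a Hilbert cube.

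\begin{definition}
We let $\alpha_a$ be the induced based-free action of $G$ on $\mathbf{Q}/K_a$.
\end{definition}

If $a$ and $a'$ enumerate the same set, then a permutation of $\bb{N}\times\bb{N}$ carries $K_a$ to $K_{a'}$, since every term is repeated infinitely often. Hence $\alpha_a$ and $\alpha_{a'}$ are conjugate.

The assignment $a\mapsto\alpha_a$ is Borel. First, $K_a$ is a decreasing intersection of compact sets, each depending on only finitely many digits of $a$, so it is a Borel function of $a$. Next, choose an invariant metric $\mathrm{dist}\le1$ on $\mathbf{Q}$, and continuous functions $\phi_n:\mathbf{Q}\to[0,1]$ which separate points and include the constant $1$. The map
\[y\mapsto\bigl(\mathrm{dist}(y,K_a)\,\phi_n(\gamma^{-1}y)\bigr)_{\gamma\in G,\ n\in\bb{N}}\]
identifies $\mathbf{Q}/K_a$ with an invariant compact subset of $[0,1]^{G\times\bb{N}}$, which depends continuously on $K_a$.

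\subsection{Patterns.} Let $\mathcal{Q}$ be the countable family consisting of $\id_Y$ and the maps $q_u$.

\begin{definition}
Consider a based-free action of $G$ on a Hilbert cube, with fixed point $*$. A \emph{germ} is a $C$-map $\gamma:O\setminus\{*\}\to Y$, where $O$ is an invariant open neighbourhood of $*$. Its \emph{pattern} is the set of those $q\in\mathcal{Q}$ for which $q\gamma$ is $C$-homotopic to the constant map at the base point on some smaller punctured invariant neighbourhood.
\end{definition}

The set of patterns of all germs is clearly a conjugacy invariant. To compute it, for a based $C$-map $\phi:\widehat{X}_u\to Y$ and an infinite word $\omega\succeq u$, put
\[\Pi(\omega;\phi)=\{q\in\mathcal{Q}:\ q\phi\text{ becomes based $C$-null on }\widehat{X}_{\omega|l}\text{ for some }l\ge|u|\}.\]
There are only countably many pairs $(u,\phi)$ up to homotopy, and $\Pi(\omega;\phi)$ is a Borel function of $\omega$.

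\begin{lemma}\label{lem:patterns}
Every pattern of $\alpha_a$ is a finite intersection of sets of the form $\Pi(a_i;\phi)$, and each such set $\Pi(a_i;\phi)$ is a pattern of $\alpha_a$. The only pattern of the standard action is $\mathcal{Q}$.
\end{lemma}

\begin{proof}
The punctured invariant neighbourhoods of the fixed point are the sets $O\setminus K_a$, for invariant open $O\supset K_a$ in $\mathbf{Q}$. Since $K_a$ is a $Z$-set, $O\setminus K_a\to O$ is a non-equivariant homotopy equivalence. The action on its source is free, so $O\setminus K_a$ is $C$-homotopy equivalent to $O\times EC$, compatibly with shrinking $O$. The systems $\{O\}$ and $\{Z_k\}$ are both equivariant ANR-expansions of $K_a$, so they are isomorphic as pro-objects of the equivariant homotopy category \cite{AntonyanMardesic87}. Therefore, naturally in the $C$-complex $Y'$,
\[\colim_O\,[O\setminus K_a,Y']^C\cong\colim_k\,[Z_k\times EC,Y']^C.\]

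Since $Z_k$ is based-free, restriction to its base point gives a fibre sequence
\[\Map_*^C(Z_k,Y')\to\Map^C(Z_k\times EC,Y')\to(Y')^{hC}.\]
The second map has a section. So a based $C$-map $Z_k\to Y'$ is based $C$-null exactly when the induced map on $Z_k\times EC$ is $C$-homotopic to the constant map.

Moreover $Y$ is $p$-complete and $Y^C=*$. The generalized Sullivan conjecture, proved in \cite{Carlsson91,Lannes92}, says that $(Y^C)^\wedge_p\simeq(Y^\wedge_p)^{hC}$ for a finite $C$-complex. Thus $Y^{hC}$ is contractible, and every germ is represented by a based $C$-map $Z_k\to Y$ for some $k$.

Such a map is a finite family of maps $\phi_{ij}:\widehat{X}_{a_i|k}\to Y$, and its pattern is $\bigcap_{i,j}\Pi(a_i;\phi_{ij})$. Taking all but one of the $\phi_{ij}$ to be constant realizes any single $\Pi(a_i;\phi)$. Finally, the standard action is obtained by replacing $K_a$ and every $Z_k$ with a point.
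\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}.} Let $\phi_0:\widehat{X}_\emptyset=G_+\wedge_CY\to Y$ be the $C$-map which collapses all summands but that of the identity coset, and write $\Pi(\omega)=\Pi(\omega;\phi_0)$. Then $q\in\Pi(\omega)$ exactly when $qf_{\omega|l}$ is based $C$-null for some $l$. By Proposition \ref{prop:tree},
\[\id_Y\notin\Pi(\omega),\qquad q_u\notin\Pi(\omega)\ \text{ if }u0\preceq\omega,\qquad q_u\in\Pi(\omega)\ \text{ if }u1\preceq\omega.\]
In particular $\Pi(\omega)\ne\mathcal{Q}$, and the map $\omega\mapsto\Pi(\omega)$ is injective.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each $\alpha_a$ has the pattern $\Pi(a_1)\ne\mathcal{Q}$, so it is not standard.

For $n\ge1$, let $\mathcal{R}_n$ be the set of tuples $(\omega,\omega_1,\dots,\omega_n)$ in $2^{\bb{N}}$ such that $\Pi(\omega)$ is a finite intersection of sets of the form $\Pi(\omega_i;\phi)$. This is a Borel set. For fixed $\omega_1,\dots,\omega_n$ there are countably many such intersections, and hence countably many such $\omega$. By the Kuratowski--Ulam theorem, $\mathcal{R}_n$ is meagre. By Mycielski's theorem \cite[Theorem 19.1]{Kechris95}, there is a Cantor set $\mathcal{P}\subset2^{\bb{N}}$ such that no tuple of distinct points of $\mathcal{P}$ lies in any $\mathcal{R}_n$.

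Let $a$ be a sequence in $\mathcal{P}$. By Lemma \ref{lem:patterns} and the choice of $\mathcal{P}$,
\[\{a_i:i\in\bb{N}\}=\{\omega\in\mathcal{P}:\ \Pi(\omega)\text{ is a pattern of }\alpha_a\}.\]
The right-hand side depends only on the conjugacy class of $\alpha_a$. So conjugate actions come from sequences enumerating the same set. The converse, and the fact that the assignment is Borel, were shown in Section 7.1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Constant sequences give continuum many conjugacy classes, and there are only continuum many actions. A Borel complete invariant would give a Borel reduction of equality of countable sets of reals to equality on a Polish space, which does not exist. The orbit spaces of the $\alpha_a$ are not absolute retracts, by the theorem of West and Wong \cite{WestWong79}.

Now let $G=\bb{Z}/2$. In the orbit space of a based-free involution of $Q$, every point other than the image of the fixed point has a simply connected punctured open neighbourhood. The image of the fixed point has none, because the double cover is non-trivial over each of its punctured neighbourhoods. So a homeomorphism between two orbit spaces preserves this point. On its complement, the homeomorphism lifts to the universal covers, which are the complements of the fixed points in $Q$. The lift commutes with the involutions and extends over the one-point compactifications. Hence non-conjugate involutions have non-homeomorphic orbit spaces.
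\end{proof}

\end{document}
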